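\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Knots at branch points of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the links which occur at isolated singular points of minimal surfaces in Riemannian four-manifolds. Every link occurs, and so does every closed braid. The metric can be taken real analytic and Ricci-flat, or real analytic and conformally flat with zero scalar curvature. It follows that a knot occurs at a branch point of multiplicity $N$ if and only if its braid index is at most $N$. The surfaces are constructed by resolving the double curves of a minimal surface in $\R^3$ independently of each other. The corresponding question for the flat metric is not decided here.
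\end{abstract}

\maketitle

\section{Introduction}

A small sphere around a singular point of an irreducible complex curve germ in $\C^2$ meets the curve in an iterated torus knot \cite{Br}. Complex curves are minimal surfaces. This paper is about the knots and links which arise in the same way from arbitrary minimal surfaces in dimension four.

Let $g$ be a Riemannian metric near $0\in\R^4$. A {\em minimal disk} is a germ of a nonconstant conformal harmonic map $X\colon(\C,0)\to(\R^4,0)$. The order of vanishing $N$ of $X$ is its {\em multiplicity}, and the center of the disk is a {\em branch point} if $N\geq2$. A {\em minimal germ} is a finite collection of minimal disks. It has an {\em isolated singularity} if the disjoint union of the punctured disks is injectively immersed. Its intersection with a small sphere is then a link, the {\em link of the singularity}.

Write $\zeta=x_1+ix_2$. We call a germ {\em horizontal} if each of its disks satisfies
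$$\zeta=z^N+O(|z|^{N+1}),\qquad x_3,\,x_4=O(|z|^{N+1}),$$
where $N$ is the multiplicity of that disk. Over a small circle $|\zeta|=\epsilon$, a horizontal germ with an isolated singularity is a closed braid. We show that there is no restriction on this braid. Let $\delta$ denote the Euclidean metric.

\begin{theorem}\label{main}
Let $\beta$ be a closed braid and let $q\geq1$. There is a real analytic metric $g=\delta+O(|x|^q)$ near $0\in\R^4$ and a horizontal minimal germ for $g$ with an isolated singularity whose braid is $\beta$. The metric can be chosen in either of the following classes:
\begin{enumerate}
\item conformally flat metrics with zero scalar curvature,
\item Ricci-flat metrics.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is proved in Section 3. It gives the following classification, where the metric may again be required to lie in either class.

\begin{corollary}\label{class}
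Every link is the link of an isolated singularity of a minimal surface in a real analytic Riemannian four-manifold. A knot occurs at a branch point of multiplicity $N\geq2$ if and only if its braid index is at most $N$.
\end{corollary}

The singularities can also be placed on closed surfaces.

\begin{corollary}\label{closed}
For every link $L$ there is a smooth metric on $S^4$, conformal to the round one, and a closed oriented branched minimal surface which is embedded away from one point and has link $L$ at that point.
\end{corollary}

Both corollaries are proved in Section 4.

Our method resembles one in Bj\"orklund's work on real algebraic knots \cite{Bj}. He obtains knots from curves with several self intersections, which lie where several walls of the discriminant meet, by resolving the self intersections independently. He moves between such curves by keeping a projection fixed and changing only the height function. We do the same with surfaces. We start from a minimal surface in $\R^3\subset\R^4$ with many double curves and resolve them with a height function $x_4=h$. In flat space $h$ would have to be harmonic, which leaves only two parameters in each order. Curvature supplies a right hand side for the equation, but this is determined by an analytic tensor, which has a single value on each double curve. The main step is to make the Laplacian of $h$ vanish to high order along the double curves while $h$ has prescribed signs there.

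Micallef and White \cite{MW} described the local structure of branch points in Riemannian manifolds. They showed that area minimizing surfaces and pseudoholomorphic curves give only iterated torus knots, like complex curves. Ville \cite{Vi} studied the braids of branch points in four-manifolds. Soret and Ville \cite{SV,SV2} took up the question of which knots occur without the minimizing assumption. Working in flat $\R^4$, they found non-fibered examples and studied the family of Lissajous-toric knots. To our knowledge it was not known, for any class of metrics, that all knots occur. Theorem \ref{main} answers the question in the Riemannian setting of \cite{MW}. It does not answer it for the flat metric, see Remark \ref{flat}.

Two further ideas have precedents. Lemma \ref{heights} is a variant of the fact that every link is obtained from a torus braid by changing crossings \cite{Ma}. Terms of higher order are used to resolve singular braids in Bode's construction of real polynomial singularities \cite{Bo}.

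\section{Preliminaries}

This section contains our conventions, two elementary facts about braids, and the one result on the Einstein equations that we need.

\subsection{Analytic functions}
All functions are germs at the origin. A real analytic function on a disk is a convergent series in $z$ and $\bar z$. We complexify it by replacing $\bar z$ with an independent variable $w$. Its {\em order} is the lowest degree in this series.

For an analytic function $f(x_1,x_2,x_3)$ put
$$\hat f=\sum_{i\geq0}\frac{(-1)^i}{(2i+1)!}\,x_4^{2i+1}\Delta^if.$$
This series converges by the Cauchy--Kovalevskaya theorem and defines a harmonic function on $\R^4$. The quotient $\hat f/x_4$ is analytic, has the same order as $f$, and equals $f$ on $x_4=0$. For tensors the operation is applied to each entry.

\subsection{Horizontal germs and braids}
On a horizontal disk of multiplicity $N$, the function $\zeta$ is an $N$-fold covering away from the center. Over a small sector of the $\zeta$-plane a horizontal germ is therefore a union of graphs, which we call its {\em sheets}. The singularity is isolated exactly when different sheets are disjoint for $\zeta\neq0$. We write $\varphi=\arg\zeta$.

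\begin{lemma}\label{link}
The link of a horizontal germ with an isolated singularity is the closed braid lying over a small circle $|\zeta|=\epsilon$.
\end{lemma}

\begin{proof}
For $0\leq t\leq1$ the function $|\zeta|^2+t(x_3^2+x_4^2)$ has positive radial derivative on each small punctured disk. Its level set at $\epsilon^2$ therefore cuts the germ in a link which varies smoothly with $t$. Each level set is embedded in the unit sphere by radial projection, and this gives the isotopy.
\end{proof}

The next lemma shows that any projection which oscillates often enough can be lifted to a given braid.

\begin{lemma}\label{heights}
Let $a_1,\dots,a_n$ be continuous functions on $[0,2\pi]$ with $a_i(2\pi)=a_{\pi(i)}(0)$ for a permutation $\pi$. Suppose that $[0,2\pi]$ is divided into $e$ intervals, and that every difference $a_i-a_l$ with $i\neq l$ takes both signs inside each of them. Let $\beta$ be the closure of a braid word with at most $e$ letters whose permutation is conjugate to $\pi$. Then there are continuous functions $y_i$ with $y_i(2\pi)=y_{\pi(i)}(0)$ such that the strands $(a_i,y_i)$ form $\beta$. The same braid is obtained from any other heights for which $y_i-y_l$ has the same sign wherever $a_i=a_l$.
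\end{lemma}

\begin{proof}
Place the strands at the heights $1,\dots,n$, in an order which conjugates $\pi$ to the permutation of the word. Use one interval for each letter. If the letter is $\sigma_r^{\pm1}$, exchange the two strands at the heights $r$ and $r+1$ and keep the other heights constant. Make the exchange during a short time in which the $a$-coordinates of these two strands are different. Both orders of the $a$-coordinates are available, so we can give the exchange either sign. The projection to the $(\varphi,y)$-cylinder is then the diagram of the word. For the last statement, interpolate linearly between the two systems of heights.
\end{proof}

\subsection{Jets of Ricci-flat metrics}
Gasqui \cite{Ga} proved that the Einstein equations are formally integrable. For a formally integrable analytic system, every jet which solves the prolonged equations is the jet of an analytic solution \cite{Go}. We use this in the following form, and only for part (2) of Theorem \ref{main}.

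\begin{theorem}[\cite{Ga,Go}]\label{jets}
Let $g_1$ be a real analytic metric near $0\in\R^4$ with $\Ric(g_1)=O(|x|^r)$, where $r\geq1$. Then there is a real analytic Ricci-flat metric $g$ near $0$ with $g=g_1+O(|x|^{r+2})$.
\end{theorem}

\section{Realization of closed braids}

We now prove Theorem \ref{main}. Fix a word for $\beta$, and let $N_1,\dots,N_k$ be the lengths of the cycles of its permutation. Fix an integer $e\geq k+2$ which is at least the length of the word.

\subsection{The singular surface}
For $j=1,\dots,k$ put
$$p_j=N_j(e+j)+1,\qquad e_j=p_j/N_j.$$
Then $p_j$ is prime to $N_j$. The numbers $e_j$ are distinct and lie in $(e,2e]$, so
\begin{equation}\label{gap}
3e_j-2>e_l\quad\text{for all }j,l.
\end{equation}
Let $c_j$ be complex numbers of modulus one. Omitting the index, we define a map $X^0$ on the $j$-th disk by
$$\zeta=z^N-\kappa\,\bar c^{\,2}\,\bar z^{\,2p-N},\qquad x_3=\re(cz^p),\qquad x_4=0,\qquad\text{where }\ \kappa=\frac{p^2}{4N(2p-N)}.$$
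The map is harmonic. It is conformal because
$$X^0_z\cdot X^0_z=\zeta_z\,(\bar\zeta)_z+(x_3)_z^2=-N\kappa(2p-N)c^2z^{2p-2}+\tfrac14c^2p^2z^{2p-2}=0.$$
Thus $X^0$ is a horizontal minimal germ in flat $\R^3$, made of disks of Enneper type.

Since $\zeta=z^N(1+O(|z|^{2p-2N}))$, the sheets of the $j$-th disk are the graphs $x_3=a(\zeta)$ of functions
\begin{equation}\label{sheet}
a=\re(\alpha\zeta^{e_j})+O(|\zeta|^{3e_j-2}).
\end{equation}
Here a branch of $\zeta^{1/N_j}$ is fixed, and $\alpha=c_j\omega^{p_j}$ with $\omega^{N_j}=1$ takes $N_j$ distinct values on the unit circle. The error is analytic in $|\zeta|^{1/N_j}$ and $\varphi$, so the estimate may be differentiated.

Call a direction in the $\zeta$-plane {\em special} for the $j$-th disk if one of the leading terms in \eqref{sheet} vanishes on it, or if two of them agree on it. There are finitely many special directions, and changing $c_j$ rotates them. We choose the $c_j$ so that no direction is special for two different disks.

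\begin{lemma}\label{double}
The difference of two sheets of $X^0$ has the form
$$|\zeta|^{e'}\bigl(\re(\lambda\exp(ie'\varphi))+o(1)\bigr),\qquad\lambda\neq0,\quad e<e'\leq2e,$$
where the error tends to zero together with its derivative in $\varphi$. No three sheets meet over a small $\zeta\neq0$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{sheet}, with $e'$ the smaller of the two exponents.

Suppose that three sheets meet over a sequence of points tending to $0$. We may assume that the directions of these points converge. The sheets do not all belong to one disk, since three points on a circle are not collinear. Among the disks involved, let the $j$-th have the smallest exponent. The common value of the three sheets is $o(|\zeta|^{e_j})$, so the limit direction is special for this disk.

If only one of the sheets belongs to the $j$-th disk, the equality of the other two makes the direction special for another disk. If two of them belong to it, both their leading terms vanish in the limit direction, so their coefficients $\alpha$ are opposite. The sum of these two sheets is then $O(|\zeta|^{3e_j-2})$, and so is the common value. By \eqref{gap} the direction is special for the disk of the third sheet. Both cases contradict the choice of the $c_j$.
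\end{proof}

So the self intersections of $X^0$ are finitely many arcs issuing from the origin. Exactly two sheets cross along each of them, transversally. We call them the {\em double arcs}. Over a small circle $|\zeta|=\epsilon$ we obtain the projection of a closed braid with one crossing on each double arc. Up to isotopy this projection does not depend on $\epsilon$.

Let $\cO$ be the ring of $k$-tuples of real analytic germs, one on each disk. We call an element {\em nontrivial} if it is not identically zero on any disk. Put $\rho=|\zeta|^2\circ X^0\in\cO$. The following lemma is the classical description of elements of the conductor by Lagrange interpolation.

\begin{lemma}\label{interpolation}
There is a real analytic function $W(x_1,x_2,x_3)$ such that $W\circ X^0=0$ and the element $\sigma=(\partial_3W)\circ X^0$ has the following properties.
\begin{enumerate}
\item It is nontrivial and vanishes on the preimages of the double arcs.
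\item For every $G\in\cO$ and $M\geq0$ there is a real analytic function $b(x_1,x_2,x_3)$, divisible by $|\zeta|^{2M}$, with $b\circ X^0=\sigma\rho^MG$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each disk the complexification of $(\zeta,\bar\zeta)$ is a map of $(z,w)$ with lowest terms $(z^N,w^N)$. It is finite of degree $N^2$. Let $P_1,\dots,P_d$ be the preimages, on all the disks, of a small generic point $(x_1,x_2)\in\C^2$, and let $u_i=x_3(P_i)$. Put
$$W=\prod_i(x_3-u_i),\qquad b_0=\sum_iG(P_i)\prod_{l\neq i}(x_3-u_l).$$
These are polynomials in $x_3$. Their coefficients are bounded and holomorphic outside the branch locus, so they extend holomorphically. They are real because conjugation permutes the preimages. By substitution $W\circ X^0=0$ and $b_0\circ X^0=\sigma G$, so we can take $b=|\zeta|^{2M}b_0$.

At $P_i$ we have $\sigma=\prod_{l\neq i}(u_i-u_l)$, which vanishes where two sheets meet. It remains to see that the $u_i$ are distinct at some point. Give the complexified $(\zeta,\bar\zeta)$ the value $(t\xi,t\xi')$ and let $t\to0^+$. The values $u_i$ on the $j$-th disk have the leading terms
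$$\tfrac12\bigl(c_j\omega^{p_j}\xi^{e_j}+\bar c_j\omega'^{\,p_j}\xi'^{\,e_j}\bigr)t^{e_j},\qquad\omega^{N_j}=\omega'^{\,N_j}=1.$$
For generic $\xi,\xi'$ these are nonzero and distinct, since $p_j$ is prime to $N_j$. Different disks have different exponents $e_j$.
\end{proof}

In particular, each of the two preimages of a double arc is a half-branch of a real analytic curve in one of the disks. We call these half-branches the {\em marked arcs}. Since there are no triple points, each marked arc is paired with exactly one other.

\subsection{Lemmas used in the proof of Theorem \ref{main}}
We construct in turn a height function, a metric for which the lifted surface is almost minimal, and an exact minimal surface close to it.

\begin{lemma}\label{height}
Let $\Theta\in\cO$ be nontrivial, and assign a sign to each marked arc. There is a number $\ell\geq0$ such that for every $M\geq1$ there is an $h\in\cO$ with the following properties.
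\begin{enumerate}
\item $h$ is divisible by $z\bar z\rho^M$.
\item $h_{z\bar z}$ is divisible by $\Theta\rho^M$.
\item On each marked arc $h$ has the assigned sign, and $|h|\geq\mathrm{const}\cdot|\zeta|^{2M+\ell}$ with a positive constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat one disk at a time, taking $h=0$ if it has no marked arcs. Let $f_1,\dots,f_\nu$ be the irreducible real equations of the branches which contain marked arcs, and let $f$ be their product. Since $f$ is reduced,
$$D=f_zf_{\bar z}=\tfrac14|\nabla f|^2$$
is positive on the marked arcs away from the origin. By unique factorization there are $J\geq1$ and a germ $\tau$ prime to $f$ such that $\Theta$ divides $f^J\tau$. The function $U=z\bar zD\tau$ does not vanish on the marked arcs away from the origin.

There is an analytic function $s$ which has the assigned sign on each marked arc. Indeed, let $t$ be a primitive real parameter on the branch $f_i=0$. Every sufficiently high power of $t$ is the restriction of an analytic function. Choosing $\pm t^r$ with $r$ even or odd, we get a function $s_i$ with any given signs on the two halves of the branch. Take $s=\sum_is_i\prod_{l\neq i}f_l^2$.

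Put
$$h_0=U^{4J+4}\rho^{M+2J+2}s.$$
We correct $h_0$ by terms which vanish on $f=0$. For any analytic $F$ we have
$$(f^{i+2}F)_{z\bar z}=(i+1)(i+2)f^iDF+f^{i+1}L_i(F),$$
where $L_i$ is a linear differential operator of order two with analytic coefficients. Suppose that $i<J$ and that
\begin{equation}\label{induction}
(h_i)_{z\bar z}=f^iG_i,\qquad G_i\text{ is divisible by }U^{4J+2-3i}\rho^{M+2J-2i}.
\end{equation}
This holds for $i=0$. The function $F_i=G_i/((i+1)(i+2)D)$ is analytic, and we set
$$h_{i+1}=h_i-f^{i+2}F_i.$$
Then $(h_{i+1})_{z\bar z}=-f^{i+1}L_i(F_i)$. Division by $D$ costs one factor $U$, and two differentiations cost at most $U^2\rho^2$. So \eqref{induction} holds for $i+1$.

Let $h=h_J$. Then $h_{z\bar z}$ is divisible by $f^J\tau\rho^M$, which gives (2). Both $h_0$ and all the $F_i$ are divisible by $U\rho^M$, which gives (1). On a marked arc $h=h_0$. The function $U^{4J+4}\rho^{2J+2}s$ has the assigned sign there and vanishes to a finite order which does not depend on $M$. This gives (3).
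\end{proof}

We will use real analytic metrics of the form
\begin{equation}\label{form}
g=\delta+x_4A+O(|x|^{2m}),\qquad A=O(|x|^m),
\end{equation}
where $m\geq2$ and $A$ is a real analytic symmetric tensor. In the expression $A(X^0_z,X^0_{\bar z})$ the tensor is evaluated at $X^0$.

\begin{lemma}\label{metric}
Fix one of the two classes of metrics in Theorem \ref{main}. There is a quotient $\Lambda$ of two nontrivial elements of $\cO$ with the following property. For every $m\geq2$ and every real analytic function $b(x_1,x_2,x_3)=O(|x|^{m+2})$, the class contains a metric of the form \eqref{form} with
$$\tfrac12A(X^0_z,X^0_{\bar z})=\Lambda\cdot(b\circ X^0).$$
\end{lemma}

\begin{proof}
Put $E=X^0_z\cdot X^0_{\bar z}$. For the first class take $g=(1+\hat b)^2\delta$. Its scalar curvature is $-6(1+\hat b)^{-3}\Delta\hat b=0$. It has the form \eqref{form} with $A=2(\hat b/x_4)\delta$, and we can take $\Lambda=E$.

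For the second class put $\chi=Wb$, with $W$ from Lemma \ref{interpolation}. Let $T$ be the symmetric tensor with
$$T_{11}=\partial_2^2\chi,\qquad T_{12}=T_{21}=-\partial_1\partial_2\chi,\qquad T_{22}=\partial_1^2\chi$$
and all other entries zero. Then $\dv T=0$ and $T=O(|x|^m)$. Hence $\hat T$ is harmonic and divergence free on $\R^4$. Put
$$\gamma=\hat T-\tfrac12(\tr\hat T)\delta,\qquad\text{so that}\qquad\gamma-\tfrac12(\tr\gamma)\delta=\hat T.$$
The linearization of the Ricci tensor at $\delta$ sends $\gamma$ to the tensor with entries
$$\tfrac12\bigl(-\Delta\gamma_{il}+\partial_i(\dv\hat T)_l+\partial_l(\dv\hat T)_i\bigr)=0.$$
Since $\gamma=O(|x|^{m+1})$, we get $\Ric(\delta+\gamma)=O(|x|^{2m})$. Theorem \ref{jets} gives a Ricci-flat metric of the form \eqref{form} with $A=\gamma/x_4$.

On $x_4=0$ we have $A=T-\frac12(\tr T)\delta$. Let $n=(n_1,n_2,n_3)$ be a unit normal to $X^0$ in $\R^3$. The trace of $A$ over the tangent plane is $-T(n,n)$. As $X^0$ is conformal, this gives
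$$\tfrac12A(X^0_z,X^0_{\bar z})=-\tfrac14E\,T(n,n).$$
The vector $v=(n_2,-n_1,0)$ is tangent to the surface, and $W$ vanishes on the surface. Therefore
$$T(n,n)=\Hess\chi(v,v)=b\cdot\Hess W(v,v).$$
We take $\Lambda=-\frac14E\Hess W(v,v)$. This is a quotient of analytic functions, because $n=\pm\nabla W/|\nabla W|$ wherever $\sigma\neq0$.

It remains to check that $\Lambda$ is not identically zero on any disk. On a sheet $x_3=a(\zeta)$ the vector $v$ is tangent to the level curves of $a$. Differentiating $W(x_1,x_2,a)=0$ twice gives $\Hess W(v,v)=-\sigma\Hess a(v,v)$. By \eqref{sheet}, $a$ has the leading term $\re\psi$ with $\psi=\alpha\zeta^{e_j}$. Up to a positive factor, the leading term of $\Hess a(v,v)$ is $-\re\bigl(\psi''\,\overline{\psi'}^{\,2}\bigr)$. This is not identically zero, since the argument of $\psi''\,\overline{\psi'}^{\,2}$ is $-e_j\varphi$ plus a constant.
\end{proof}

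Write $\mathbf e=(0,0,0,1)$. The next lemma is proved by the classical method of solving a characteristic problem in the complexified disk.

\begin{lemma}\label{solve}
Let $g$ have the form \eqref{form}. Consider one disk of $X^0$, of multiplicity $N$. Let $h$ be a real analytic function on it which is divisible by $z\bar z$, has order at least $mN$, and satisfies
$$h_{z\bar z}=\tfrac12A(X^0_z,X^0_{\bar z}).$$
Then there is a real analytic minimal disk $X$ for $g$ with $X=X^0+h\mathbf e+O(|z|^{2mN})$.
\end{lemma}

\begin{proof}
Complexify $g$, and put $Y=X^0+h\mathbf e$. We have to solve
\begin{equation}\label{harmonic}
X_{zw}=-\Gamma(X)(X_z,X_w),\qquad g(X_z,X_z)=0,
\end{equation}
where $\Gamma$ denotes the Christoffel symbols.

We first choose the values on $w=0$. Write $X^0_z(z,0)=z^{N-1}V(z)$. Then $V\cdot V=0$ and $V(0)=\frac N2(1,-i,0,0)$. The vector $\eta=(1,i,0,0)$ has $V(0)\cdot\eta\neq0$. By the implicit function theorem, the equation
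$$g_x\bigl(V(z)+\mu\eta,\,V(z)+\mu\eta\bigr)=0$$
has a holomorphic solution $\mu(z,x)=O(|g_x-\delta|)$. Let $F$ solve
$$F'=z^{N-1}\bigl(V(z)+\mu(z,F)\eta\bigr),\qquad F(0)=0.$$
Then $g(F',F')=0$. The curve $F$ has order $N$ and its fourth coordinate is zero, so $\mu(z,F)=O(|z|^{2mN})$ by \eqref{form}. Hence $F(z)=X^0(z,0)+O(|z|^{2mN})$.

Put $\bar F(w)=\overline{F(\bar w)}$. For a holomorphic function $Z(z,w)$ with values in $\C^4$ define
$$X=F(z)+\bar F(w)+\int_0^z\!\!\int_0^wZ.$$
On a bidisc of small radius $r$, the functions $X$, $X_z$ and $X_w$ depend on $Z$ with Lipschitz constant $O(r)$ in the supremum norm. Also $\Gamma(0)=0$. So $Z\mapsto-\Gamma(X)(X_z,X_w)$ is a contraction of the unit ball of bounded holomorphic functions. Its fixed point solves the first equation in \eqref{harmonic}, and by uniqueness $X$ is real on $w=\bar z$. That equation implies $\partial_w\,g(X_z,X_z)=0$. Since $g(X_z,X_z)$ vanishes on $w=0$, the second equation holds as well.

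To prove the estimate, we show that the contraction preserves the closed condition that $Z-Y_{zw}$ has order at least $2mN-2$. Assume this condition. As $h$ vanishes on both axes, $X-Y$ has order at least $2mN$. In particular $X$ has order $N$, and its fourth coordinate has order at least $mN$. By \eqref{form} all the Christoffel symbols are $O(|x|^m)$. The terms of $\Gamma(X)(X_z,X_w)$ with a lower index equal to $4$ therefore have order at least
$$mN+(mN-1)+(N-1)\geq2mN-1.$$
For lower indices $i,l\leq3$ we have
$$\Gamma_{il}=-\tfrac12A_{il}(x_1,x_2,x_3,0)\,\mathbf e+x_4\,O(|x|^{m-1})+O(|x|^{2m-1}).$$
The two error terms contribute terms of order at least $(2m-1)N+2(N-1)\geq2mN-1$. In the main term we may replace the first three coordinates of $X$ by $X^0$, with an error of order at least $2mN-1$. Up to these errors $-\Gamma(X)(X_z,X_w)$ equals $\frac12A(X^0_z,X^0_w)\,\mathbf e=Y_{zw}$, as required.
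\end{proof}

\subsection{Resolving the double arcs}

\begin{proof}[Proof of Theorem \ref{main}]
Divide a small circle $|\zeta|=\epsilon$ into $e$ equal intervals. By Lemma \ref{double}, the difference of any two sheets of $X^0$ takes both signs inside each interval. Going around the circle permutes the sheets in cycles of lengths $N_1,\dots,N_k$. So Lemma \ref{heights} gives heights which lift the projection to $\beta$. At each crossing, assign the sign $+$ to the marked arc of the upper strand and the sign $-$ to that of the lower strand.

Choose a class of metrics and write $\Lambda=\Lambda_1/\Lambda_2$ as in Lemma \ref{metric}. Apply Lemma \ref{height} with $\Theta=\sigma\Lambda_1$. Let $\ell$ be the number given there, and fix $M$ with
$$M\geq e,\qquad2M>\ell+4,\qquad2M\geq q+2.$$
We obtain a function $h$ with $h_{z\bar z}=\sigma\Lambda_1\rho^MG$ for some $G\in\cO$. Lemma \ref{interpolation} gives an analytic function $b=O(|x|^{2M})$ with $b\circ X^0=\sigma\rho^M\Lambda_2G$. Thus
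$$h_{z\bar z}=\Lambda\cdot(b\circ X^0).$$
Put $m=2M-2$. Lemma \ref{metric} gives a metric $g=\delta+O(|x|^q)$ in the chosen class, and the hypotheses of Lemma \ref{solve} hold on every disk. We get a horizontal minimal germ $X$ for $g$ with
\begin{equation}\label{close}
X=Y+O(|\zeta|^{4M-4}),\qquad Y=X^0+h\mathbf e.
\end{equation}

Write the sheets of $Y$ as graphs $(x_3,x_4)=(a_i(\zeta),y_i(\zeta))$. On each double arc the two heights have opposite signs, as assigned above. By the last statement of Lemma \ref{heights}, the braid of $Y$ is $\beta$.

We estimate the distance between two sheets $i$ and $l$ over the same point $\zeta$. Constants may now depend on $M$. On a double arc of this pair, Lemma \ref{height} gives
$$|y_i-y_l|\geq\mathrm{const}\cdot|\zeta|^{2M+\ell}.$$
Since $h$ is divisible by $\rho^M$, we have $\partial_\varphi y_i=O(|\zeta|^{2M})$. So the same bound, with a smaller constant, holds within an angular distance $\mathrm{const}\cdot|\zeta|^{\ell}$ of the arc. At all other points Lemma \ref{double} gives
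$$|a_i-a_l|\geq\mathrm{const}\cdot|\zeta|^{2e+\ell}.$$
As $M\geq e$, the distance between the two sheets is everywhere at least $\mathrm{const}\cdot|\zeta|^{2M+\ell}$.

The functions defining the sheets have bounded gradients. So by \eqref{close}, each sheet of $X$ differs from the corresponding sheet of $Y$ by $O(|\zeta|^{4M-4})$. Since $4M-4>2M+\ell$, the sheets stay disjoint for small $\zeta\neq0$ during the linear interpolation from $Y$ to $X$. Hence $X$ has an isolated singularity, and its braid is $\beta$.
\end{proof}

\section{Knots, links and closed surfaces}

Here we deduce the two corollaries and comment on the flat case.

\begin{proof}[Proof of Corollary \ref{class}]
By Alexander's theorem every link is a closed braid, so the first statement follows from Theorem \ref{main} and Lemma \ref{link}. A knot of braid index at most $N$ is a closed braid on exactly $N$ strands, after stabilization. Its permutation is a single cycle, so the germ constructed above is one disk of multiplicity $N$.

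Conversely, consider a minimal disk of multiplicity $N$ for an analytic metric. It is real analytic, and we choose linear coordinates with $g(0)=\delta$. By \eqref{harmonic} the lowest term of its Taylor series is harmonic and conformal, so it equals $\re(Vz^N)$ with $V\cdot V=0$. After a rotation and a rescaling of $z$ the disk is horizontal. By Lemma \ref{link} its knot is a closed braid on $N$ strands.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Realize $L$ by a minimal germ for a conformally flat metric $g$, and regard $\R^4$ as a subset of $S^4$. Choose a smooth metric $g_1$, conformal to the round one, which equals $g$ on a small ball $B$ around the origin. The oriented link on $\partial B$ bounds an oriented surface in the complementary ball. So the germ extends to a closed oriented surface $\Sigma$ which is smoothly embedded away from the origin.

Let $H$ be the trace of the second fundamental form of $\Sigma$ with respect to $g_1$. It vanishes in $B$. For the metric $\exp(2u)g_1$ it is replaced by $\exp(-2u)(H-2\nabla^\perp u)$. Take a thin tubular neighborhood of the part of $\Sigma$ outside a smaller concentric ball. At the point with normal coordinate $\nu$ put $u=\frac12\langle H,\nu\rangle$, multiplied by a cutoff function of $|\nu|$ which equals one near zero. Extend $u$ by zero. Then $u$ is smooth, it vanishes near the origin, and $2\nabla^\perp u=H$ along $\Sigma$. So $\Sigma$ is minimal for $\exp(2u)g_1$.
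\end{proof}

\begin{remark}
Soret and Ville \cite{SV} showed that their simple minimal knots, which are determined by the lowest terms of the coordinates, are reversible or fully amphicheiral. The knot $8_{17}$ is neither, and it has braid index three. By Corollary \ref{class} it occurs at a branch point of multiplicity three in a Ricci-flat manifold.
\end{remark}

\begin{remark}\label{flat}
A metric which belongs to both classes of Theorem \ref{main} is flat. Our construction needs curvature, and we do not know whether every knot occurs in flat $\R^4$. Theorem \ref{main} does limit the possible obstructions. None can follow from Ricci-flatness alone, from conformal flatness alone, or from agreement with the flat metric to a fixed finite order.
\end{remark}

\end{document}
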